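# BNS polytopes without the agrarian hypothesis, and Bieri's conjecture on groups of deficiency one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of a 2-complex with vanishing second $L^2$-Betti number is locally indicable. We deduce Bieri's conjecture: a group of deficiency one with non-empty Bieri–Neumann–Strebel invariant is an ascending HNN extension of a finitely generated free group. Friedl's conjecture, that the invariant of a group of deficiency one is determined by a polytope, follows. We also treat all three-dimensional Poincaré duality groups. This removes the hypotheses "agrarian" and "of type F" from Kielak's polytope theorem.

## 1. Introduction

Let $G$ be a group with a finite generating set $S$. Its Cayley graph has edges joining $g$ to $sg$ for $s\in S$. The Bieri–Neumann–Strebel invariant $\Sigma(G)$ is the set of non-zero $\phi\in H^1(G;\mathbb R)$ for which the subgraph spanned by $\{g:\phi(g)\ge 0\}$ is connected.

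An *integral polytope* $P\subset H_1(G;\mathbb R)$ is the convex hull of a finite non-empty set of lattice points. Let $F_\phi(P)$ be the face on which $\phi$ is minimal. The *duals* of a face $F$ are the connected components of $\{\phi\ne0: F_\phi(P)=F\}$. We say that $\Sigma(G)$ is *determined by $P$* if it is a union of duals of faces. It is *determined by the vertices of $P$* if it is a union of duals of vertices. The second, stronger form is the one in Thurston's theorem on fibred faces.

An *ascending HNN extension* with base $B$ is a group
$$\langle B,t\mid t^{-1}bt=\theta(b),\ b\in B\rangle,$$
where $\theta\colon B\to B$ is an injective homomorphism. (It is called descending in [Ki].) A group has *positive deficiency* if it has a finite presentation with more generators than relators. It is *locally indicable* if every non-trivial finitely generated subgroup maps onto $\mathbb Z$. It is *agrarian* if its integral group ring embeds in a division ring.

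### Previous results

**Theorem (Kielak [Ki]).** *The invariant $\Sigma(G)$ is determined by an integral polytope if $G$ is one of the following:*

1. *an ascending HNN extension of a finitely generated free group;*
2. *the fundamental group of a compact connected oriented 3-manifold;*
3. *an agrarian three-dimensional Poincaré duality group of type F;*
4. *an agrarian group of deficiency one.*

Friedl conjectured that the conclusion holds for every group with an aspherical presentation of deficiency one (see [Ki, §5]). Bieri [Bi] conjectured that every group of deficiency one with $\Sigma(G)\neq\emptyset$ lies in class 1.

Polytope theorems for two-generator one-relator groups and for agrarian groups were also proved by Friedl–Tillmann [FT] and Henneke–Kielak [HK1, HK2]. Jaikin-Zapirain and López-Álvarez [JLA] proved the Atiyah conjecture for locally indicable groups. Hence case 4 covers the locally indicable groups of deficiency one.

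Bieri's conjecture was known when $\Sigma(G)$ contains a pair $\pm\phi$, by [Bi], building on Kochloukova [Ko]. It was also known when the base of the HNN extension is of type $FP_2$. Button [Bu] records the remaining case as open. The $FP_2$ condition is available if one assumes the Atiyah conjecture or local indicability, by Jaikin-Zapirain–Linton [JL]. See [KLL] and [FL] for related results that use the Atiyah conjecture.

### New results

**Theorem A.** *Let $G$ be a finitely generated group with a finite-index subgroup which*

- *(a) has positive deficiency; or*
- *(b) has geometric dimension at most 2 and vanishing second $L^2$-Betti number; or*
- *(c) is a three-dimensional Poincaré duality group.*

*Then $\Sigma(G)$ is determined by the vertices of an integral polytope.*

*If $G\not\cong\mathbb Z$ itself satisfies (a) or (b), and $\Sigma(G)\ne\emptyset$, then one can take the $L^2$-torsion polytope, and $\Sigma(G)=\Sigma^\infty(G;\mathbb Z)$.*

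Thus "agrarian" and "of type F" can be deleted from Kielak's theorem, and the conclusion holds in the vertex form throughout. In particular Friedl's conjecture is true, even without asphericity. Cases (a) and (b) rest on the following structure theorem.

**Theorem B.** *Let $G$ satisfy (a) or (b). If $G$ is an ascending HNN extension with finitely generated base $B$, then $B$ is free. In particular, Bieri's conjecture is true.*

The key step is to show that the ring-theoretic hypotheses of the earlier work hold automatically.

**Theorem C.** *Let $X$ be a connected CW complex of dimension at most 2, not necessarily finite, with $b_2^{(2)}(\widetilde X)=0$. Then $\pi_1X$ is locally indicable.*

This is predicted by a conjecture attributed to Gromov, which relates $b_2^{(2)}=0$ to Wise's non-positive immersions; see [FLS, Conjecture 1.1]. In geometric dimension 2, Theorem C removes the local indicability hypothesis from the homological coherence theorem [JL, Theorem 1.2].

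**Corollary D.**

1. *A group of positive deficiency contains a non-abelian free group, or is $\mathbb Z$, or is a Baumslag–Solitar group $BS(1,m)$ with $m\neq0$.*
2. *An amenable group of geometric dimension at most 2 is metabelian.*
3. *A group of positive deficiency with $\Sigma(G)\ne\emptyset$ is residually finite and coherent.*

Degrijse [De] proved that amenable groups of cohomological dimension 2 are solvable, assuming that the group ring has no zero divisors.

**Method and credit.** The proof of Theorem C uses Howie's towers of infinite cyclic covers [Ho]. It follows the outline of Wise's proof that non-positive immersions imply local indicability [Wi]. The new point is the choice of coefficients. We do not try to control the $L^2$-homology of the universal covers of the complexes in the tower. Instead we pull back the von Neumann algebra of the bottom group as a local system. An argument going back to Adams [Ad] then shows that $H_2$ vanishes at every level.

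Case (c) of Theorem A is independent of the rest. It is close to work of Hillman–Kochloukova [HiK] and may be known to experts. We prove it so that all of Kielak's theorem becomes unconditional.

## 2. Quoted results

We write $H_i(G;V)=\operatorname{Tor}_i^{\mathbb ZG}(\mathbb Z,V)$ for a left module $V$. Standard facts about group homology are in [Br]. We use one of them repeatedly:

**(∗)** If $\operatorname{cd}G\le2$ and $V\subseteq V'$, then $H_2(G;V)\to H_2(G;V')$ is injective, because $H_3(G;V'/V)=0$.

### $L^2$-Betti numbers

See [Lü, Chapters 1, 6, 8]. Let $\mathcal N(G)\supset\mathbb ZG$ be the group von Neumann algebra. Its Ore localisation $\mathcal U(G)$ contains it and is flat over it. Every $\mathcal N(G)$-module has a dimension, which is additive in short exact sequences.

For a connected complex $Y$ and a homomorphism $\rho\colon\pi_1Y\to G$, put
$$b_i^{(2)}(Y;\rho)=\dim H_i(Y;\mathcal N(G)).$$
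When $\rho$ is the identity, this is $b_i^{(2)}(\widetilde Y)$. The latter equals $b_i^{(2)}(\pi_1Y)$ if $i\le1$ or $Y$ is aspherical.

- **(L1)** If $Y$ is finite, then $\chi(Y)=\sum_i(-1)^ib_i^{(2)}(Y;\rho)$. Also $b_0^{(2)}(Y;\rho)=1/|\operatorname{im}\rho|$, where $1/\infty=0$.
- **(L2)** A non-zero submodule of a free $\mathcal N(G)$-module has positive dimension.
- **(L3)** If $G_0\le G$ has finite index, then $b_1^{(2)}(G_0)=[G:G_0]\,b_1^{(2)}(G)$. If $G$ is generated by $d$ elements, then $b_1^{(2)}(G)\le d$.
- **(L4)** For $H\le G$ we have $\mathcal N(H)\subseteq\mathcal N(G)$. The sum $\sum_{gH\in G/H}g\,\mathcal N(H)$ in $\mathcal N(G)$ is direct, as one sees from Fourier coefficients.
- **(L5)** If $G$ is countable and locally indicable, there is a division ring $\mathcal D$ with $\mathbb ZG\subseteq\mathcal D\subseteq\mathcal U(G)$ [JLA].

### Σ-invariants

Here $G$ is finitely generated.

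- **(S1)** If $\Sigma(G)\neq\emptyset$, then it contains an epimorphism onto $\mathbb Z$, and $G$ is an ascending HNN extension with finitely generated base [BNS].
- **(S2)** If $G_0\le G$ has finite index, then $\phi\in\Sigma(G)$ if and only if $\phi|_{G_0}\in\Sigma(G_0)$ [BNS, Str].
- **(S3)** In Kielak's classes 1 and 2, $\Sigma(G)$ is determined by the vertices of an integral polytope. In class 1 with non-trivial base one can take the $L^2$-torsion polytope, and $\Sigma(G)=\Sigma^\infty(G;\mathbb Z)$ [Ki, Theorems 5.29 and 5.34].

The Novikov ring $\Lambda_\phi$ consists of the formal sums $\sum a_gg$, with $a_g\in\mathbb Z$, whose support meets each set $\{\phi\le c\}$ in a finite set. The Bieri–Renz invariants are denoted $\Sigma^m(G;\mathbb Z)$, and $\Sigma^1(G;\mathbb Z)=\Sigma(G)$.

- **(S4)** Let $G$ be of type $FP_m$, and let $\phi\colon G\to\mathbb Z$ be onto. Then $\phi\in\Sigma^m(G;\mathbb Z)$ if and only if $H_i(G;\Lambda_\phi)=0$ for all $i\le m$ (Sikorav; see [Bi]). If $\pm\phi\in\Sigma^m(G;\mathbb Z)$, then $\ker\phi$ is of type $FP_m$ [BR].

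## 3. Local indicability

In this section, homology with local coefficients is ordinary homology, so chains have finite support.

**Lemma 3.1.** *Let $Y$ be a simplicial complex of dimension at most 2. Let $V$ be a local system of abelian groups on $Y$ with $H_2(Y;V)=0$. Let $p\colon Y'\to Y$ be either the inclusion of a subcomplex or a regular cover with deck group $\mathbb Z$. Then $H_2(Y';p^*V)=0$.*

*Proof.* There are no 3-simplices, so $H_2$ is the group of 2-cycles. This settles the case of a subcomplex.

In the case of a cover, let $z$ generate the deck group and put $C_i=C_i(Y;V)$. Choosing a lift of each simplex identifies $C_i(Y';p^*V)$ with the group $C_i[z^{\pm1}]$ of Laurent polynomials with coefficients in $C_i$. The boundary map commutes with $z$, and the chain map $p_*$ is evaluation at $z=1$.

Multiplication by $z-1$ on $C_i[z^{\pm1}]$ is injective, and its image is $\ker p_*$. It increases the difference between the top and bottom degrees of a non-zero element by one. Hence a non-zero 2-cycle $c$ can be written as
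$$c=(z-1)^kc',\qquad k\ge0,\quad p_*c'\ne0 .$$
From $(z-1)^k\partial c'=0$ we get $\partial c'=0$. So $p_*c'$ is a non-zero 2-cycle on $Y$, a contradiction. ∎

**Lemma 3.2.** *Let $X$ be a simplicial complex of dimension at most 2, and let $V$ be a local system with $H_2(X;V)=0$. Let $f\colon K\to X$ be a simplicial map, where $K$ is finite and connected and $H^1(K;\mathbb Z)=0$. Then $f$ factors as*
$$K\longrightarrow Y\xrightarrow{\ q\ }X,$$
*where $Y$ is a finite connected complex of dimension at most 2 with $H^1(Y;\mathbb Z)=0$ and $H_2(Y;q^*V)=0$.*

*Proof.* We construct complexes $Y_i$ of dimension at most 2, surjective simplicial maps $f_i\colon K\to Y_i$, and simplicial maps $q_i\colon Y_i\to X$, such that
$$q_if_i=f,\qquad H_2(Y_i;q_i^*V)=0 .$$
Start with $Y_0=f(K)$. It has these properties by Lemma 3.1.

If $H^1(Y_i;\mathbb Z)=0$, stop. Otherwise there is an epimorphism $\pi_1Y_i\to\mathbb Z$. Let $p\colon\widehat Y_i\to Y_i$ be the corresponding connected cover, with the lifted triangulation. Since $\operatorname{Hom}(\pi_1K,\mathbb Z)=0$, the map $f_i$ lifts to a simplicial map $f_{i+1}\colon K\to\widehat Y_i$. Put
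$$Y_{i+1}=f_{i+1}(K),\qquad q_{i+1}=q_i\circ p|_{Y_{i+1}} .$$
Two applications of Lemma 3.1 give $H_2(Y_{i+1};q_{i+1}^*V)=0$.

The map $p$ sends $Y_{i+1}$ onto $Y_i$. If this restriction were injective on vertices, it would be a simplicial isomorphism, and its inverse would be a section of $p$. A connected cover of degree greater than one has no section. So $Y_{i+1}$ has more vertices than $Y_i$.

No $Y_i$ has more vertices than $K$. The process therefore stops, and its last complex is the required $Y$. ∎

**Proof of Theorem C.** Replace $X$ by a homotopy equivalent simplicial complex of dimension at most 2, and put $G=\pi_1X$. The module $H_2(X;\mathcal N(G))$ is a submodule of the free module of 2-chains, and it has dimension zero. By (L2),
$$H_2(X;\mathcal N(G))=0. \tag{1}$$

Let $H=\langle h_1,\dots,h_n\rangle\le G$ have no epimorphism onto $\mathbb Z$. We must show that $H$ is trivial.

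The abelianisation of $H$ is finite. So there are relations $r_1,\dots,r_n$ among the $h_i$ whose exponent-sum vectors span $\mathbb Q^n$. Let $K$ be a triangulation of the presentation complex of
$$\langle x_1,\dots,x_n\mid r_1,\dots,r_n\rangle .$$
Then $H^1(K;\mathbb Z)=0$. The assignment $x_i\mapsto h_i$ is realised by a map $f\colon K\to X$. After subdividing $K$, we may assume that $f$ is simplicial. Up to conjugacy, $f_*(\pi_1K)=H$.

By (1), we may apply Lemma 3.2 with $V=\mathcal N(G)$. Let $q\colon Y\to X$ be the resulting map, and put $\rho=q_*\colon\pi_1Y\to G$. The image of $\rho$ contains a conjugate of $H$.

We compute $\chi(Y)$ in two ways. Since $H^1(Y;\mathbb Z)=0$, ordinary homology gives
$$\chi(Y)=1+b_2(Y)\ge1 .$$
Since $b_2^{(2)}(Y;\rho)=0$, (L1) gives
$$\chi(Y)=b_0^{(2)}(Y;\rho)-b_1^{(2)}(Y;\rho)\le\frac1{|\operatorname{im}\rho|}\le\frac1{|H|}.$$
Hence $|H|=1$. ∎

## 4. Bieri's conjecture

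Let $\mathcal W$ be the class of fundamental groups of complexes $X$ as in Theorem C. By (1) and the inclusion $\mathbb ZG\subset\mathcal N(G)$, such a complex has $H_2(\widetilde X;\mathbb Z)=0$. It is therefore aspherical. So $\mathcal W$ is exactly the class of groups satisfying condition (b).

The class $\mathcal W$ is closed under subgroups. Indeed, if $H\le G\in\mathcal W$, then $H$ has geometric dimension at most 2. Shapiro's lemma, (L4) and (∗) give
$$H_2(H;\mathcal N(H))\cong H_2(G;\mathbb ZG\otimes_{\mathbb ZH}\mathcal N(H))\hookrightarrow H_2(G;\mathcal N(G))=0 .$$

The next lemma is the standard mapping torus argument of Lück; compare [Hi, Chapter 2].

**Lemma 4.1.** *Let $G$ be an ascending HNN extension with finitely generated base $B$. Then $b_1^{(2)}(G)=0$. If $G$ also has positive deficiency, then $G\in\mathcal W$.*

*Proof.* Let $B$ be generated by $d$ elements. Let $\deg\colon G\to\mathbb Z$ send $B$ to $0$ and $t$ to $1$. Its kernel is the increasing union of the groups $t^kBt^{-k}$, for $k\ge0$. So the subgroup $\deg^{-1}(m\mathbb Z)$, of index $m$, is generated by $B$ and $t^m$. By (L3),
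$$b_1^{(2)}(G)\le(d+1)/m\quad\text{for every }m\ge1 .$$
Thus $b_1^{(2)}(G)=0$.

Now let $X$ be the complex of a presentation of positive deficiency. As $G$ is infinite, (L1) gives $b_2^{(2)}(\widetilde X)=\chi(X)\le0$. Hence $b_2^{(2)}(\widetilde X)=0$. ∎

Given Theorem C, the next statement follows by the method of [JL, Theorem 1.2]. We include the short proof over $\mathbb Z$.

**Proposition 4.2.** *Every finitely generated group $H\in\mathcal W$ is of type $FP$.*

*Proof.* By Theorem C and (L5), there is a division ring $\mathcal D$ with $\mathbb ZH\subseteq\mathcal D\subseteq\mathcal U(H)$. Equation (1) and flatness give $H_2(H;\mathcal U(H))=0$. So $H_2(H;\mathcal D)=0$ by (∗).

Since $H$ is finitely generated and $\operatorname{cd}H\le2$, there is an exact sequence of right modules
$$0\to P\to\mathbb ZH^n\to\mathbb ZH\to\mathbb Z\to0$$
with $P$ projective. The kernel of $P\otimes_{\mathbb ZH}\mathcal D\to\mathcal D^n$ is $H_2(H;\mathcal D)=0$. So $P\otimes\mathcal D$ is spanned over $\mathcal D$ by finitely many elements $p_1,\dots,p_r$ of $P$.

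Write $P$ as a direct summand of a free module $F$. The $p_i$ lie in the span $F_0$ of finitely many basis elements. Every $p\in P$ therefore maps into $F_0\otimes\mathcal D\subseteq F\otimes\mathcal D$. As $\mathbb ZH\to\mathcal D$ is injective, all other coordinates of $p$ vanish. So $P\subseteq F_0$.

The retraction $F\to P$ now maps $F_0$ onto $P$. Hence $P$ is finitely generated. ∎

It remains to treat a base of type $FP$. This is the previously known case, and we give a direct proof.

**Proposition 4.3.** *Let $G$ be an ascending HNN extension with base $B$. If $\operatorname{cd}G\le2$ and $B$ is of type $FP$, then $B$ is free.*

*Proof.* Let $V$ be any left $\mathbb ZB$-module. We show that $H_2(B;V)=0$.

With $\deg$ as in Lemma 4.1, write
$$M=\mathbb ZG\otimes_{\mathbb ZB}V=\bigoplus_{k\in\mathbb Z}M_k,$$
where $M_k$ is spanned by the elements $g\otimes v$ with $\deg g=k$. Since $gM_k=M_{k+\deg g}$, the group
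$$\widehat M=\Big\{(m_k)\in\prod_kM_k:\ m_k=0\text{ for all sufficiently large }k\Big\}$$
is a $G$-module containing $M$.

The Mayer–Vietoris sequence of the HNN extension contains
$$H_2(B;\widehat M)\xrightarrow{1-\tau}H_2(B;\widehat M)\to H_2(G;\widehat M)\to H_1(B;\widehat M)\xrightarrow{1-\tau}H_1(B;\widehat M).$$
Here $\tau$ is induced by the pair of maps $b\mapsto t^{-1}bt$ and $m\mapsto t^{-1}m$.

As $B$ is of type $FP$, its homology commutes with both direct products and direct sums. So $H_i(B;\widehat M)$ consists of the sequences $(x_k)$ with $x_k\in H_i(B;M_k)$ and $x_k=0$ for large $k$. By naturality, $\tau$ acts coordinatewise and lowers $k$ by one. Hence $1-\tau$ is bijective. Its inverse sends $(x_k)$ to the sequence whose $k$-th term is the finite sum $\sum_{j\ge0}\tau^jx_{k+j}$.

It follows that $H_2(G;\widehat M)=0$. By Shapiro's lemma and (∗),
$$H_2(B;V)\cong H_2(G;M)\hookrightarrow H_2(G;\widehat M)=0 .$$

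Let $I$ be the augmentation ideal of $\mathbb ZB$. We have shown that $\operatorname{Tor}_1^{\mathbb ZB}(I,V)=H_2(B;V)=0$ for all $V$, so $I$ is flat. It is also finitely presented, and therefore projective. Thus $\operatorname{cd}B\le1$, and $B$ is free by Stallings' theorem [St]. ∎

**Proof of Theorem B.** We have $G\in\mathcal W$, by assumption in case (b) and by Lemma 4.1 in case (a). In particular $\operatorname{cd}G\le2$. The finitely generated subgroup $B$ also lies in $\mathcal W$, so it is of type $FP$ by Proposition 4.2. By Proposition 4.3 it is free.

If $G$ has deficiency one and $\Sigma(G)\ne\emptyset$, then (S1) supplies an ascending HNN decomposition with finitely generated base. That base is free, which is Bieri's conjecture. ∎

## 5. Poincaré duality groups

A $PD_3$-group is a group $G$ of type $FP$ such that $H^i(G;\mathbb ZG)$ is zero for $i\ne3$ and infinite cyclic for $i=3$. It is *orientable* if $G$ acts trivially on $H^3(G;\mathbb ZG)$. We assume neither finite presentability nor the existence of a finite free resolution.

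The following lemma replaces the von Neumann finiteness of Novikov rings used in [Ko, Bi, Ki].

**Lemma 5.1.** *Let $G$ be a group and $\phi\colon G\to\mathbb Z$ an epimorphism. Let $A$ be a $p\times q$ matrix over $\mathbb ZG$ that is injective on $\mathcal N(G)^q$. Then $A$ is injective on $\Lambda_\phi^q$.*

*Proof.* Let $N=\ker\phi$ and choose $t$ with $\phi(t)=1$. We use $\phi$ to assign degrees. In particular, the $k$-th summand of $\bigoplus_kt^k\mathcal N(N)\subseteq\mathcal N(G)$ has degree $k$.

Suppose $Av=0$ with $0\ne v\in\Lambda_\phi^q$. Multiply $A$ on the left and $v$ on the right by powers of $t$, so that their homogeneous decompositions are
$$A=A_0+\dots+A_d,\qquad v=v_0+v_1+\cdots,\qquad v_0\ne0 .$$
By (L2), the number $\delta=\dim_{\mathcal N(N)}v_0\,\mathcal N(N)$ is positive.

Fix $m\ge1$. For $0\le j<m$, let $w_j\in\mathbb ZG^q$ be the part of $vt^j$ of degree less than $m$. Define right $\mathcal N(N)$-submodules of $\mathcal N(G)^q$ by
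$$W_j=\sum_{j\le i<m}w_i\,\mathcal N(N),\qquad W_m=0 .$$

Taking the component of degree $j$ maps $W_j$ onto $v_0t^j\mathcal N(N)$ and kills $W_{j+1}$. This image has dimension $\delta$, since conjugation by $t$ is a trace-preserving automorphism of $\mathcal N(N)$. By additivity,
$$\dim_{\mathcal N(N)}W_0\ge m\delta .$$

On the other hand, $Avt^j=0$. So $Aw_j$ has non-zero components only in degrees $m,\dots,m+d-1$. Therefore $A$ embeds $W_0$ in a free $\mathcal N(N)$-module of rank $pd$. This gives $m\delta\le pd$ for all $m$, a contradiction. ∎

**Proposition 5.2.** *An orientable $PD_3$-group $G$ with $\Sigma(G)\ne\emptyset$ is the fundamental group of a closed orientable 3-manifold that fibres over the circle.*

*Proof.* By (S1), there is an epimorphism $\phi\colon G\to\mathbb Z$ in $\Sigma(G)$. By (S1) and Lemma 4.1, $b_1^{(2)}(G)=0$. Poincaré duality gives $b_2^{(2)}(G)=0$.

Choose generators $s_1=t,s_2,\dots,s_n$ of $G$ with $\phi(t)=1$. Extend the map $\mathbb ZG^n\to\mathbb ZG$, $e_i\mapsto s_i-1$, to a resolution of $\mathbb Z$ of length 3 by finitely generated projective left modules. Its dual is a resolution $P_*$ of $\mathbb Z$ by finitely generated projective right modules, with
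$$P_3=\mathbb ZG,\qquad P_2=\mathbb ZG^n,\qquad\partial_3(x)=\big((s_i-1)x\big)_i .$$
Let $A$ be the restriction of $\partial_2$ to the last $n-1$ summands of $P_2$. We embed $P_1$ as a direct summand of a finitely generated free module, and so regard $A$ as a matrix.

For a ring $R\supseteq\mathbb ZG$, consider the natural map
$$\ker(A\text{ on }R^{n-1})\longrightarrow H_2(G;R).$$
If $t-1$ is not a zero divisor in $R$, then $\operatorname{im}\partial_3$ meets $0\oplus R^{n-1}$ trivially, and this map is injective. If $t-1$ is a unit, then $R^n=\operatorname{im}\partial_3\oplus(0\oplus R^{n-1})$. In that case the map is bijective, and also $H_3(G;R)=0$.

As $t$ has infinite order, $t-1$ is not a zero divisor in $\mathcal N(G)$. So the kernel of $A$ on $\mathcal N(G)^{n-1}$ has dimension zero, and it vanishes by (L2). By Lemma 5.1, $A$ is injective over $\Lambda_\phi$, where $t-1$ is a unit. Hence
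$$H_2(G;\Lambda_\phi)=H_3(G;\Lambda_\phi)=0 .$$
The homology in degrees 0 and 1 vanishes by (S4).

Thus $P_*\otimes\Lambda_\phi$ is a bounded acyclic complex of projective modules, so it is contractible. Consequently $H^*(G;\Lambda_\phi)=0$, with $\Lambda_\phi$ regarded as a right module.

Inversion in $G$ gives an anti-isomorphism $\Lambda_\phi\to\Lambda_{-\phi}$. Together with Poincaré duality, this yields
$$H_{3-i}(G;\Lambda_{-\phi})\cong H^i(G;\Lambda_\phi)=0\quad\text{for all }i .$$
By (S4), $N=\ker\phi$ is of type $FP_3$, and hence of type $FP$.

A normal subgroup of type $FP$ with quotient $\mathbb Z$ in a $PD_3$-group is a $PD_2$-group [Hi, Theorem 1.19]. By the theorem of Eckmann, Müller and Linnell [Ec], $N$ is the fundamental group of a closed aspherical surface. By the Dehn–Nielsen theorem, conjugation by $t$ is induced by a homeomorphism of this surface. Its mapping torus is a closed aspherical 3-manifold with fundamental group $G$. It is orientable because $H_3(G;\mathbb Z)\cong\mathbb Z$. ∎

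## 6. Proofs of Theorem A and Corollary D

**Proof of Theorem A.** Let $G_0$ be the given finite-index subgroup. In case (c), pass to a further subgroup of index at most 2, so that $G_0$ is orientable.

We first show that $\Sigma(G_0)$ is determined by the vertices of an integral polytope $P_0$. If $\Sigma(G_0)=\emptyset$ or $G_0\cong\mathbb Z$, take a point. Otherwise there are two cases.

- In cases (a) and (b), (S1) and Theorem B show that $G_0$ is an ascending HNN extension of a non-trivial finitely generated free group.
- In case (c), Proposition 5.2 shows that $G_0$ is the fundamental group of a closed orientable 3-manifold.

In either case (S3) provides $P_0$. Taking $G_0=G$, it also gives the last sentence of the theorem.

Now let $\iota\colon H_1(G_0;\mathbb R)\to H_1(G;\mathbb R)$ be the natural map. Then $P=\iota(P_0)$ is an integral polytope. A non-zero character $\phi$ of $G$ has non-zero restriction $\phi_0$ to $G_0$, and
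$$F_\phi(P)=\iota\big(F_{\phi_0}(P_0)\big),\qquad F_{\phi_0}(P_0)=P_0\cap\iota^{-1}\big(F_\phi(P)\big).$$

Let $\phi\in\Sigma(G)$. By (S2), $\phi_0\in\Sigma(G_0)$, so $F_{\phi_0}(P_0)$ is a vertex $v$. By the first formula, $F_\phi(P)$ is a vertex. Let $C$ be the dual of this vertex that contains $\phi$.

By the second formula, the restrictions of the characters in $C$ all have minimal face $v$. They form a connected set containing $\phi_0$. So they lie in the same dual of $v$ as $\phi_0$, and hence in $\Sigma(G_0)$. By (S2), $C\subseteq\Sigma(G)$. Thus $\Sigma(G)$ is a union of duals of vertices of $P$. ∎

**Proof of Corollary D.** Let $H$ be a non-trivial finitely generated group that satisfies (a) or (b) and has no non-abelian free subgroup. Then $H$ is of type $FP_2$ and maps onto $\mathbb Z$. This is clear in case (a). In case (b) it follows from Proposition 4.2 and Theorem C.

By Bieri–Strebel [BS], a group of type $FP_2$ that maps onto $\mathbb Z$ is an HNN extension with finitely generated base. If both associated subgroups were proper, $H$ would contain a non-abelian free group. So the extension is ascending, after inverting the stable letter if necessary. By Theorem B the base is free, and so it is trivial or infinite cyclic. Hence $H$ is $\mathbb Z$ or some $BS(1,m)$. This proves part 1.

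An amenable group has $b_2^{(2)}=0$, by the theorem of Cheeger and Gromov [Lü, Theorem 7.2]. So the preceding argument applies to every non-trivial finitely generated subgroup of an amenable group of geometric dimension at most 2. All these subgroups are metabelian, and therefore so is the group. This proves part 2.

Ascending HNN extensions of finitely generated free groups are residually finite [BoS] and coherent [FH]. So part 3 follows from (S1) and Theorem B. ∎

## 7. Sharpness and scope

The bound on the deficiency in Theorem A is sharp, and the $L^2$-hypothesis in (b) cannot be dropped. The group $F_2\times F_2$ has deficiency zero and geometric dimension 2. Its invariant is
$$\Sigma(F_2\times F_2)=(\mathbb R^2\smallsetminus0)\times(\mathbb R^2\smallsetminus0).$$
This set is connected, is not convex, and is not all of $\mathbb R^4\smallsetminus0$. The duals of vertices of a polytope are open and pairwise disjoint, and each is convex or equal to $\mathbb R^4\smallsetminus0$. So this invariant is not determined by the vertices of any polytope.

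The tower argument needs an actual 2-complex. We make no claim about Theorem C with cohomological dimension in place of geometric dimension. Also, Proposition 4.2 shows that finitely generated groups in $\mathcal W$ are of type $FP$; it does not show that they are finitely presented.

## References

[Ad] J. F. Adams, *A new proof of a theorem of W. H. Cockcroft*, J. London Math. Soc. 30 (1955).

[Bi] R. Bieri, *Deficiency and the geometric invariants of a group*, with an appendix by P. Schweitzer, J. Pure Appl. Algebra 208 (2007).

[BNS] R. Bieri, W. D. Neumann, R. Strebel, *A geometric invariant of discrete groups*, Invent. Math. 90 (1987).

[BR] R. Bieri, B. Renz, *Valuations on free resolutions and higher geometric invariants of groups*, Comment. Math. Helv. 63 (1988).

[BS] R. Bieri, R. Strebel, *Almost finitely presented soluble groups*, Comment. Math. Helv. 53 (1978).

[BoS] A. Borisov, M. Sapir, *Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms*, Invent. Math. 160 (2005).

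[Br] K. S. Brown, *Cohomology of Groups*, Springer, 1982.

[Bu] J. O. Button, *Rank 1 phenomena for groups of positive deficiency*, arXiv:2510.15469.

[De] D. Degrijse, *Amenable groups of finite cohomological dimension and the zero divisor conjecture*, preprint, 2016.

[Ec] B. Eckmann, *Poincaré duality groups of dimension two are surface groups*, in Combinatorial Group Theory and Topology, Ann. of Math. Stud. 111, 1987.

[FH] M. Feighn, M. Handel, *Mapping tori of free group automorphisms are coherent*, Ann. of Math. 149 (1999).

[FL] S. P. Fisher, M. Linton, *On the Novikov cohomology of HNN extensions*, arXiv:2611.37821.

[FLS] S. P. Fisher, M. Linton, P. Sánchez-Peralta, *Coherent RFRS groups*, arXiv:2603.16763.

[FT] S. Friedl, S. Tillmann, *Two-generator one-relator groups and marked polytopes*, arXiv:1501.03489.

[HK1] F. Henneke, D. Kielak, *Agrarian and $L^2$-invariants*, arXiv:1809.08470.

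[HK2] F. Henneke, D. Kielak, *The agrarian polytope of two-generator one-relator groups*, arXiv:1912.04650.

[Hi] J. A. Hillman, *Four-Manifolds, Geometries and Knots*, Geom. Topol. Monogr. 5, 2002.

[HiK] J. A. Hillman, D. H. Kochloukova, *Finiteness conditions and $PD_r$-group covers of $PD_n$-complexes*, Math. Z. 256 (2007).

[Ho] J. Howie, *On pairs of 2-complexes and systems of equations over groups*, J. Reine Angew. Math. 324 (1981).

[JL] A. Jaikin-Zapirain, M. Linton, *On the coherence of one-relator groups and their group algebras*, Ann. of Math. 201 (2025).

[JLA] A. Jaikin-Zapirain, D. López-Álvarez, *The strong Atiyah and Lück approximation conjectures for one-relator groups*, Math. Ann. 376 (2020).

[Ki] D. Kielak, *The Bieri–Neumann–Strebel invariants via Newton polytopes*, Invent. Math. 219 (2020); arXiv:1802.07049.

[Ko] D. H. Kochloukova, *Some Novikov rings that are von Neumann finite and knot-like groups*, Comment. Math. Helv. 81 (2006).

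[KLL] P. Kropholler, P. Linnell, W. Lück, *Groups of small homological dimension and the Atiyah conjecture*, in Geometric and Cohomological Methods in Group Theory, LMS Lecture Note Ser. 358, 2009.

[Lü] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and K-Theory*, Springer, 2002.

[St] J. R. Stallings, *On torsion-free groups with infinitely many ends*, Ann. of Math. 88 (1968).

[Str] R. Strebel, *Notes on the Sigma invariants*, arXiv:1204.0214.

[Wi] D. T. Wise, *Coherence, local indicability and nonpositive immersions*, J. Inst. Math. Jussieu 21 (2022).
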